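# Smooth quasi-periodic solutions of the unforced Euler equations on the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $C^\infty$ time quasi-periodic solutions, with any number of independent frequencies, of the unforced incompressible Euler equations on the round two-sphere, rotating or not. They are nonlinear superpositions of Rossby–Haurwitz waves of different degrees. They exist for a set of frequency vectors of positive measure, and all their particle trajectories are quasi-periodic. No external parameter is used.

## 1. Introduction

Let $\lambda$ be the longitude on $S^2\subset\mathbb R^3$, let $z=x_3$, and put $\{f,h\}=x\cdot(\nabla f\times\nabla h)=f_\lambda h_z-f_zh_\lambda$. On the sphere rotating with speed $\Omega$, the Euler equations for the velocity $u_\psi=x\times\nabla\psi$ are
$$\partial_t\Delta\psi+\{\psi,\Delta\psi+2\Omega z\}=0.\tag{$E_\Omega$}$$

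Write $N(n)=n(n+1)$. For $\Omega=\frac12$, a spherical harmonic $Y$ of degree $n$ and order $m$ gives the exact solution $\operatorname{Re}(e^{imt/N(n)}Y)$, a Rossby–Haurwitz wave. Waves of different degrees interact. We show that suitable superpositions of arbitrarily many of them persist for all time.

Given degrees $\mathbf n=(n_1,\dots,n_\nu)$, let $Y_j$ be the $L^2$-normalization of $(x_1+ix_2)^{n_j}$, and set
$$\omega_j^\circ=\frac1{n_j+1},\qquad \Theta_j(\varphi,x)=e^{i\varphi_j}Y_j+e^{-i\varphi_j}\overline{Y_j}.$$

**Theorem 1.** Let $\nu,k_0\ge2$ be integers. There are degrees $n_1<\dots<n_\nu$, an invertible real matrix $\Gamma$, a closed cube $Q\subset\Gamma\big((0,\infty)^\nu\big)$ and a constant $C$ with the following property. For all small $\varepsilon>0$ there is a closed set $O_\varepsilon\subset Q$ with $|Q\setminus O_\varepsilon|\le C\varepsilon$. For each $\xi\in O_\varepsilon$, the vector $\omega=\omega^\circ+\varepsilon^2\xi$ is Diophantine, and there is a real $\psi\in C^\infty(\mathbb T^\nu\times S^2)$ such that:

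1. $\psi(\omega t,x)$ solves $(E_{1/2})$, and $\partial_\lambda\psi=\mathbf n\cdot\partial_\varphi\psi$.
2. $\big\|\psi-\varepsilon\sum_j(\Gamma^{-1}\xi)_j^{1/2}\,\Theta_j\big\|_{C^{k_0}}\le C\varepsilon^2$.
3. The particle trajectories are $t\mapsto X(\omega t,x)$, for a smooth family $X(\varphi,\cdot)$, $\varphi\in\mathbb T^\nu$, of area-preserving diffeomorphisms.

By item 2, the map $\varphi\mapsto\psi(\varphi,\cdot)$ is an embedding, so the orbit is dense in a $\nu$-dimensional torus.

**Corollary 2.** For every $\Omega\in\mathbb R$, including $\Omega=0$, equation $(E_\Omega)$ has invariant tori of smooth solutions, of every dimension $\nu\geq2$, filled with dense quasi-periodic orbits.

Indeed, with $c=\frac12-\Omega$, the function $\psi((\omega-c\mathbf n)t,x)-cz$ solves $(E_\Omega)$. The components of $\omega-c\mathbf n$ are rationally independent for almost every $\xi$. For $\Omega=0$ these tori accumulate at a rigid rotation.

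### Previous results

Quasi-periodic Euler flows have been constructed in three main ways.

* **Gluing.** On flat tori, Crouseilles–Faou [CF] and Enciso–Peralta-Salas–Torres de Lizaur [EPT] carry compactly supported, non-interacting vortices in a locally constant flow.
* **Patches.** KAM theory gives quasi-periodic vortex patches, whose vorticity is discontinuous: Berti–Hassainia–Masmoudi [BHM], Hassainia–Hmidi–Roulley [HHR].
* **Forcing.** A quasi-periodic force supplies the frequencies in Baldi–Montalto [BM] and, on the $\beta$-plane, in Bianchini–Franzoi–Montalto–Terracina [BFMT].

The closest unforced result is by Geng–Zhou [GZ]. They construct analytic, linearly stable quasi-periodic Rossby waves for the Charney–Hasegawa–Mima equation on $\mathbb T^2$. They select the finite deformation radius in a Cantor set, so the Euler case is not covered. Similarly, Feola–Montalto–Terracina [FMT] use the depth as a parameter for three-dimensional water waves. On the sphere, the known smooth families are steady or rigidly rotating; see Constantin–Germain [CG] and Nualart [N].

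To my knowledge, Theorem 1 is the first KAM construction of time quasi-periodic solutions with smooth vorticity for the unforced two-dimensional Euler equations. It also appears to give the first smooth quasi-periodic Euler flows on the sphere that are not rigid motions of a fixed pattern. The degrees $n_j$ are specially chosen, and I claim neither stability nor analyticity in $x$.

### Method

The key idea comes from [BFMT]. For quasi-periodic traveling waves, conservation of momentum neutralizes the infinite-dimensional kernel of the dispersion. Once the transport is straightened, the linearized operator is $\omega\cdot\partial_\varphi$ plus a smoothing operator, which can be put in normal form. Three new obstacles arise here.

* There is only one momentum, so the mean drift of the particles may depend on latitude, and this prevents straightening. We solve for the particle map and leave the distribution of vorticity free. This forces the drift to vanish (§3).
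* All linear frequencies are rational. We choose the degrees arithmetically (§2).
* Some resonances between pairs of normal modes cannot be avoided, so the normal form may contain a large non-normal matrix. We control it by Puiseux expansions and a theorem of Parusiński–Rainer (§§5–6).

### Conventions

We write $\partial_t=\omega\cdot\partial_\varphi$, $N_j=N(n_j)$, $(f,h)=\int_{S^2}f\bar h$ and $|\ell|=\sum|\ell_j|$. The average in $\varphi$ is $\langle\cdot\rangle$, and $\Pi=1-\langle\cdot\rangle$. Set
$$d_0=5\nu+1,\qquad \tau=25(\nu+1),\qquad L_1=(2d_0+4)L,$$
where $L$ is a large integer.

The letter $\kappa$ denotes exponents that depend **only on $\nu$ and $k_0$**, and not on $L$ or the degrees. We first fix $L$ large compared with the finitely many such exponents below. We then fix the degrees, and finally take $\varepsilon$ small. Constants $C,c>0$ may depend on $L$ and the degrees, but not on $\varepsilon$, $\ell$ or the iteration step.

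## 2. Choice of the waves

Put $f_j=\partial_z|Y_j|^2$ and $b_{jk}=\{\overline{Y_k},Y_j\}$. Let $\psi_{jj}=0$. For $j\neq k$, let $\psi_{jk}$ be the solution of order $n_j-n_k$ of
$$\big(i(\omega_j^\circ-\omega_k^\circ)\Delta+\partial_\lambda\big)\psi_{jk}=(N_j-N_k)b_{jk}.$$
It is well defined by (N1) and (N2) below. Define
$$\Gamma_{jk}=\frac{n_jN_k}{N_j}\big((\Delta+N_j)f_k,f_j\big)+\frac i{N_j}\big((\Delta+N_k)\psi_{jk},b_{jk}\big).\tag{2.1}$$

**Lemma 3.** There are primes $g$ and $p_1<\dots<p_\nu$ such that, with $n_j=2p_j-1$ and $D=2p_1\cdots p_\nu$, we have $g\mid n_j$ and:

* **(N1)** $\omega^\circ\cdot\ell\in D^{-1}\mathbb Z\setminus\{0\}$ for $0<|\ell|\le2L_1$.
* **(N2)** If $m\in g\mathbb Z$, $0<|m|\le n$ and $m/N(n)\in D^{-1}\mathbb Z$, then $|m|=n=n_j$ for some $j$.
* **(N3)** For each $\mu\in\mathbb Q$, at most $d_0$ vectors with $|\ell|\le L_1$ satisfy $\mu+\omega^\circ\cdot\ell\in\{m/N(n):n\geq1,\ |m|\le n\}$.
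* **(N4)** $\Gamma$ is invertible.

*Proof.* Fix a prime $g>\max(56\cdot3^\nu,4L_1)$. We choose the $p_j$ inductively, with $2p_j\equiv1\pmod g$, each much larger than the previous ones. Then $p_j>g/2>2L_1$. Since $\omega^\circ_j=1/(2p_j)$, this gives (N1).

*Proof of (N2).* Let $D'=2p_1\cdots p_{j-1}$ and assume (N2) for $D'$. It is vacuous for $D'=2$. A divisor $u$ of $D'$ with $r$ odd prime factors is congruent to $2^{-r}$ or $2^{1-r}$ modulo $g$. Since $g>2^\nu+1$,
$$u\mid D',\quad u\equiv\pm2\pmod g\quad\Longrightarrow\quad u=2.\tag{2.2}$$

Let $p$ be a candidate for $p_j$. Suppose that $g\mid m$, $0<m\le n$, and $h=D'pm/N(n)$ is an integer. If $p\nmid N(n)$, the induction hypothesis applies. Otherwise write $\{n,n+1\}=\{up,up+s\}$ with $s=\pm1$. Then $m=hu(up+s)/D'$, and $m\le n$ gives $hu\le D'$.

Put $d_2=\gcd(u,D')$, $d_1=\gcd(h,D'/d_2)$, $e=D'/(d_1d_2)$, $u=d_2u'$ and $h=d_1h'$. As $D'$ is squarefree, $e$ is coprime to $hu$. Hence
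$$m=h'u'(up+s)/e,\qquad h'u'\le e,\qquad d_2u'p\equiv-s\pmod e.$$
Since $g\mid m$, one of the following holds: $g\mid h'$, or $g\mid u'$, or $d_2u'\equiv-2s\pmod g$.

If $e\le2$, then $u'=1$ and the third alternative holds. By (2.2), $u=2$ and $s=-1$. Thus $e=1$ and $m=n=2p-1$, which is allowed.

If $e>2$, then $e>g/2$. The first alternative implies $u'\le e/g$, so the three alternatives confine $u'\in[1,e]$ to at most $3e/g+2\le7e/g$ values. Each value determines $p$ modulo $e$, and there are at least $e/4$ units modulo $e$. So each quadruple $(d_1,d_2,e,s)$ excludes a fraction at most $28/g$ of the unit classes modulo $D'$. There are at most $2\cdot3^\nu$ quadruples, so some class survives. By Dirichlet's theorem it contains arbitrarily large primes with $2p\equiv1\pmod g$.

*Proof of (N3).* Let $Z_\nu$ be the set of vectors in question. Define $Z_{j-1}\subset Z_j$ by requiring that $p_j$ not divide the denominator of $\mu+\omega^\circ\cdot\ell$. Two vectors of $Z_{j-1}$ have $j$-th coordinates congruent modulo $p_j$, hence equal. So vectors of $Z_j$ agree in all coordinates beyond the $j$-th, and $\#Z_0\le1$.

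If $\ell\in Z_j\setminus Z_{j-1}$, then $p_j\mid N(n)$, so $|\mu+\omega^\circ\cdot\ell|\le1/p_j$. Two such vectors therefore satisfy
$$\Big|\sum_{k<j}\omega_k^\circ(\ell_k-\ell_k')\Big|\le\frac{L_1+2}{p_j}<\frac1{D'}$$
when $p_j$ is large. Thus $\ell_k=\ell_k'$ for $k<j$, and then $|\ell_j-\ell_j'|\le4$. So $\#(Z_j\setminus Z_{j-1})\le5$.

*Proof of (N4).* Let $n=n_j\to\infty$ with the earlier degrees fixed. We have $|Y_j|^2=c_n(1-z^2)^n$ with $c_n\asymp n^{1/2}$. Hence $\|f_j\|_{L^2}^2\asymp n^{3/2}$ and $\|\nabla f_j\|_{L^2}^2=O(n^{5/2})$, so $\Gamma_{jj}\asymp n^{9/2}$.

Let $k<j$. The pairing of $f_j$ with a fixed polynomial in $z$ is $O(1)$. So the first term of (2.1) is $O(n)$ in $\Gamma_{jk}$ and $O(n^2)$ in $\Gamma_{kj}$.

With $w=x_1+ix_2$, we have $\{\bar w^{n_k},w^n\}=2in_kn\,z\,\bar w^{n_k-1}w^{n-1}$. Thus $\|b_{jk}\|_{L^2}=O(n^{1/2})$, and $b_{jk}$ involves only degrees $n+O(1)$. On these degrees the operator defining $\psi_{jk}$ has size $\asymp n^2$. Hence $\psi_{jk}$ and $\psi_{kj}=\overline{\psi_{jk}}$ have norm $O(n^{1/2})$.

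It follows that $\Gamma_{jk}=O(n)$ and $\Gamma_{kj}=O(n^3)$. The Schur complement of the previous block is $\Gamma_{jj}+O(n^4)$, which is nonzero for large $n$. ∎

## 3. Lagrangian formulation

A function $f(\varphi,x)$ is a *traveling wave* if $\partial_\lambda f=\mathbf n\cdot\partial_\varphi f$. Its $\ell$-th Fourier coefficient then has order $\mathbf n\cdot\ell\in g\mathbb Z$. In particular $\langle f\rangle$ is zonal, that is, a function of $z$.

*Even* and *odd* refer to real functions and to the map $(\varphi,\lambda)\mapsto(-\varphi,-\lambda)$. Odd traveling waves have zero average. Scalar unknowns and data have zero mean on $S^2$, and $H^{\pm1}$ denote the Sobolev spaces of such functions.

### Norms

Write $f=\sum e^{i\ell\cdot\varphi}f_{\ell,n}(x)$, with $f_{\ell,n}$ of degree $n$. Let $w(\ell,n)\ge0$ be subadditive and nondecreasing in $n$, with $w(0,1)\le3$. Set
$$\|f\|_{r,w}=\sum_{\ell,n}e^{w(\ell,n)}(1+n)^r\|f_{\ell,n}\|_{L^2}.$$

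A product of harmonics of degrees $n\ge k$ has at most $2k+1$ components, of degree at most $n+k$. Also $\|f_k\|_\infty\le C(1+k)^{1/2}\|f_k\|_{L^2}$. So these are algebra norms for $r\ge1$, with constants independent of $w$.

The operators $\{x_j,\cdot\}$ preserve degree $n$ and have norm at most $n$ there. Gradient, divergence, curl and bracket are built from them and from multiplication by $x$, so each costs one unit of $r$.

For a Banach-valued function of $\varphi$ we also use $|u|_\rho=\sum_\ell e^{\rho|\ell|}\|\hat u(\ell)\|$.

**Lemma 4.** Let $r\ge4$ and let $\zeta$ be real and small in $\|\cdot\|_{r,w}$. There is a unique small $\chi$ such that
$$X(\zeta)=\frac{x+V}{\sqrt{1+|V|^2}},\qquad V=x\times\nabla\zeta+\nabla\chi,$$
preserves area. The map $\zeta\mapsto X=x+\{\zeta,x\}+O(\zeta^2)$ is analytic into $\|\cdot\|_{r-1,w}$, uniformly in $w$. There is a linear map $\Lambda_\zeta$ with
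$$dX(\zeta)\Lambda_\zeta\eta=\{\eta,X\},\qquad\|\Lambda_\zeta\eta\|_{r,w}\le C\|X\|_{r,w}\|\eta\|_{r,w}.$$

*Proof.* The Jacobian is $\frac12\sum\epsilon_{jkl}X_j\{X_k,X_l\}$, which equals $1+\Delta\chi$ up to quadratic terms. Its mean is $1$, because $X$ has degree one. The implicit function theorem gives $\chi$.

The variation $\delta X=\{\eta,X\}$ preserves area to first order. It induces a variation of $V=X/(X\cdot x)-x$, with Hodge decomposition $\delta V=x\times\nabla\delta\zeta+\nabla\delta\chi$. By uniqueness for the linearized constraint, $\Lambda_\zeta\eta:=\delta\zeta=\Delta^{-1}\operatorname{curl}\delta V$ has the required properties. ∎

Conversely, every area-preserving variation of $X$ equals $\{\eta,X\}$, with $\eta=\Delta^{-1}\operatorname{curl}((d_xX)^{-1}\delta X)$. All these constructions respect rotations and reflections.

### The equation

Define $\psi$ by $\partial_tX=u_\psi\circ X$. The pullback of the velocity one-form is $\sum\partial_tX_j\,dX_j$. Its differential gives Cauchy's formula for the absolute vorticity:
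$$\mathcal C:=\sum_j\{\partial_tX_j,X_j\}+X_3=(\Delta\psi+z)\circ X.$$
Equation $(E_{1/2})$ says that $\partial_t\mathcal C=0$. So it suffices to solve
$$F(\zeta,\omega):=\Pi\,\mathcal C=0.$$
The average $q=\langle\mathcal C\rangle$ is not prescribed. If $\zeta$ is an odd traveling wave, then $F$ is an even traveling wave and $q=q(z)$.

For $\delta X=\{\eta,X\}$, the Jacobi identity gives
$$\delta\mathcal C=\Delta_X\partial_t\eta+\{\eta,\mathcal C\},\qquad\Delta_X=\sum_j\{X_j,\{X_j,\cdot\}\}.\tag{3.1}$$
The operator $\Delta_X$ is symmetric, and equals $\Delta$ when $X=x$. Therefore
$$d_\zeta F\,\Lambda_\zeta\eta=\mathcal T\partial_t\eta+\Pi\{\eta,F\},\qquad\mathcal Ty:=\Pi\big(\Delta_Xy+\{\partial_t^{-1}y,q\}\big).\tag{3.2}$$
Here $\mathcal T$ acts on traveling waves with zero average. No transport term appears.

## 4. An approximate solution

Let $P$ be the projection on the harmonics $0<|\ell|\le L_1$.

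**Lemma 5.** For small $a\in\mathbb R^\nu$ there are an odd traveling wave $\zeta_0$ and a vector $\omega$, both analytic in $a$, with
$$\zeta_0=\zeta^{(1)}+O(|a|^2),\qquad\zeta^{(1)}=\sum_ja_j\frac{e^{i\varphi_j}Y_j-e^{-i\varphi_j}\overline{Y_j}}{i\omega_j^\circ},$$
$$\omega_j=\omega^\circ_j+\sum_k\Gamma_{jk}a_k^2+O(|a|^4),\qquad F(\zeta_0,\omega)=O(|a|^{L_1+1}).$$
The estimates hold with weight $3|\ell|+3n$, in $\|\cdot\|_4$ for $\zeta_0$ and in $\|\cdot\|_2$ for $F$. The vector $\omega$ is analytic in $(a_1^2,\dots,a_\nu^2)$.

*Proof.* Solve $PF=0$ among real traveling waves with $\zeta=P\zeta$, using the weight $4|\ell|+3n$ for $\zeta$ and $X$. At $(0,\omega^\circ)$ the linearization multiplies the component $(\ell,n)$ by $i(\mathbf n\cdot\ell-N(n)\,\omega^\circ\cdot\ell)$. By (N1) and (N2), this vanishes only on $e^{i\varphi_j}Y_j$ and their conjugates. Elsewhere its modulus is $\asymp N(n)$.

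The Lyapunov–Schmidt reduction gives $\zeta$ as an analytic function of $\omega$ and of complex amplitudes $(a,\bar a)$. By invariance under translations in $\varphi$,
$$\zeta\text{ and all objects built from it are power series in }a_je^{i\varphi_j},\ \bar a_je^{-i\varphi_j}.\tag{4.1}$$

The bifurcation equations are therefore $a_jg_j(|a_1|^2,\dots,|a_\nu|^2,\omega)=0$, with $g_j(0,\omega)=-N_j(\omega_j-\omega_j^\circ)/\omega_j^\circ$. For real $a$, uniqueness shows that $\zeta$ is odd. Then $F$ is even and $g_j$ is real. Solve $g_j=0$ for $\omega$. By (4.1), $F=(1-P)F=O(|a|^{L_1+1})$.

It remains to compute the quadratic term of $\omega$. The stream function $\psi=\psi^{(1)}+\psi^{(2)}+\cdots$ solves $(E_{1/2})$ to order $L_1$, and $\psi^{(1)}=\sum a_j\Theta_j$. Averaging $\partial_tX=\{\psi,x\}\circ X$ at second order gives
$$\{\langle\psi^{(2)}\rangle,x\}+\big\langle\{\zeta^{(1)},\{\psi^{(1)},x\}\}\big\rangle=0.$$
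Since $\psi^{(1)}=\omega^\circ\cdot\partial_\varphi\zeta^{(1)}$, integration by parts in $\varphi$ and the Jacobi identity yield
$$\langle\psi^{(2)}\rangle=-\tfrac12\big\langle\{\zeta^{(1)},\psi^{(1)}\}\big\rangle=-\sum_ka_k^2N_kf_k.$$

Put $B(f,h)=\{f,\Delta h\}+\{h,\Delta f\}$, so that $B(f,Y_k)=\{Y_k,(\Delta+N_k)f\}$. The harmonics $e_j+e_k$ of $\psi^{(2)}$ vanish, because $\{Y_j,Y_k\}=0$. For $j\ne k$, its harmonic $e_j-e_k$ is $a_ja_k\psi_{jk}$. Projecting the third-order equation on $e^{i\varphi_j}Y_j$ gives
$$iN_j(\omega_j-\omega_j^\circ)=\sum_ka_k^2\big(B(-N_kf_k,Y_j)+B(\psi_{jk},Y_k),\,Y_j\big)+O(|a|^4).$$
One integration by parts gives (2.1). ∎

Fix a cube $Q\subset\Gamma((0,\infty)^\nu)$. We will shrink it finitely many times, independently of $\varepsilon$. By (N4) we can solve $\omega=\omega^\circ+\varepsilon^2\xi$ for
$$a_j=\varepsilon(\Gamma^{-1}\xi)_j^{1/2}+O(\varepsilon^3),$$
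analytically in $(\xi,\varepsilon)$. Objects evaluated at $\zeta_0$ carry the subscript $0$.

**Lemma 6.** On even traveling waves, $P\mathcal T_0P$ is invertible from $H^1$-valued to $H^{-1}$-valued functions. The inverse and its $\xi$-derivatives are $O(\varepsilon^{-2})$.

*Proof.* At $\varepsilon=0$ the kernel and cokernel are spanned by the $\Theta_j$, and the restriction $T_\perp$ to their orthogonal complement is invertible.

Write $\partial_{a_k}X_0=\{\eta_k,X_0\}$ and $y_k=P\partial_t\eta_k=\Theta_k+O(\varepsilon)$. By (4.1), $(1-P)\eta_k=O(\varepsilon^{L_1})$. Also $\partial_{\omega_j}F=-(N_j/\omega_j^\circ)a_j\Theta_j+O(\varepsilon^2)$. Differentiating $F(\zeta_0,\omega)$ in $a_k$ and using (3.2), we get
$$P\mathcal T_0y_k=\sum_j\frac{2N_j}{\omega_j^\circ}\,a_j\Gamma_{jk}a_k\,\Theta_j+O(\varepsilon^3).$$
Use the $y_k$ in place of the $\Theta_k$ in the domain. The operator becomes
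$$\begin{pmatrix}\varepsilon^2\tilde\Gamma+O(\varepsilon^3)&O(\varepsilon)\\O(\varepsilon^3)&T_\perp+O(\varepsilon)\end{pmatrix},$$
with $\tilde\Gamma$ invertible on $Q$ and all entries analytic in $(\xi,\varepsilon)$. Its Schur complement is $\varepsilon^2\tilde\Gamma+O(\varepsilon^3)$. ∎

## 5. Normal form at the approximate solution

A *mode* is a spherical harmonic of degree $n$ and order $m\in g\mathbb Z\setminus\{0\}$. Its frequency is $\mu=m/N(n)$. A mode is determined by $(m,\mu)$, and only finitely many modes have $|\mu|$ above a given positive number. Let $\mathcal H\subset L^2$ be the closed span of the modes. Put
$$M=-i\partial_\lambda,\quad J=\operatorname{sign}M,\quad G=(-\Delta_X)^{-1},\quad W=q'(z)^{1/2}|M|^{1/2},\quad A=JWGW.$$
Since $\{\eta,q\}=iW\,JW\eta$,
$$\Delta_X\partial_t\eta+\{\eta,q\}=f\quad\Longrightarrow\quad(\partial_t-iA)JW\eta=-JWGf.\tag{5.1}$$

The operator $G:H^{-1}\to H^1$ is given by a Neumann series, and $\|q'-1\|_\infty\le C\|q-z\|_{3,w}$. The map $W:H^1\to L^2$ is in the Schatten class $\mathcal S_8$, because $\sum_nn\cdot n^{-4}<\infty$. Hence $A(\varphi)\in\mathcal S_4(\mathcal H)$. If $w\ge\rho|\ell|$, then $A$ depends analytically on $(X,q)$, from $\|\cdot\|_{3,w}$ to $|\cdot|_\rho$. We measure $A$, normal forms, remainders and generators in $\mathcal S_4$, and conjugating maps in operator norm.

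Traveling waves form the kernel of the *momentum* $M+i\mathbf n\cdot\partial_\varphi$. Call an operator family $A$ *admissible* if $JA(\varphi)$ is self-adjoint and $A$ commutes with the momentum. Our $A$ is admissible. At $\zeta=0$ it equals $K^\circ=\operatorname{diag}(\mu)$. After a $J$-unitary change of variables, admissibility refers to the transformed momentum.

Let $\theta<1/(4D)$ be small, and split $\mathcal H=\mathcal H_h\oplus\mathcal H_t\oplus\mathcal H_o$ as follows:

* $\mathcal H_h$ is spanned by the *high* modes, those with $|\mu|\le\theta$;
* $\mathcal H_t$ is spanned by the *tangential* modes $Y_j,\overline{Y_j}$;
* $\mathcal H_o$ is spanned by the finitely many other modes.

By (N2), for small $\theta$,
$$\operatorname{dist}(\mu,D^{-1}\mathbb Z)>\theta\quad\text{for all modes of }\mathcal H_o.\tag{5.2}$$

**Lemma 7.** For $\theta$ small enough there is a $J$-unitary family $\Phi^{(1)}(\varphi)$, analytic in $a$, such that
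$$(\Phi^{(1)})^{-1}(\partial_t-iA_0)\Phi^{(1)}=\partial_t-iK^{(1)}+O(\varepsilon^{L+1})$$
in $|\cdot|_3$. The operator $K^{(1)}$ is admissible and independent of $\varphi$, and:

1. $K^{(1)}$ is the orthogonal sum of a self-adjoint $K_h$ on $\mathcal H_h$, a block $K_t$ on $\mathcal H_t$, and blocks spanned by at most $d_0$ modes of $\mathcal H_o$.
2. At $\varepsilon=0$, $\|K_h\|\le\theta$, and the eigenvalues on $\mathcal H_o$ are real and satisfy (5.2).
3. $K_h$ is Lipschitz in $\xi$ with constant $\varepsilon^2/16$ in operator norm.
4. The eigenvalues of $K_t$ are $o(\varepsilon^2)$.
5. $(\Phi^{(1)})^{\pm1}$ are within $O(\varepsilon^L)$ of trigonometric polynomials of degree $(d_0+1)L$.
6. The transformed momentum is $M^{(1)}+i\mathbf n\cdot\partial_\varphi$, where $M^{(1)}$ is $M$ on $\mathcal H_h$, zero on $\mathcal H_t$, and scalar on each other block.

*Proof.* For $k=1,\dots,L$, conjugate by $e^{iU_k}$, with $U_k$ admissible and homogeneous of degree $k$ in $a$. By (4.1), only harmonics $|\ell|\le k$ occur at degree $k$. Removing a term requires inverting $U\mapsto(\omega^\circ\cdot\ell)U-[K^\circ,U]$. This operator has a bounded inverse on the following entries:

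* high–high entries with $\ell\ne0$, by (N1) and a Neumann series;
* entries between $\mathcal H_o$ and $\mathcal H_h$, by (5.2);
* entries between $Y_j$ or $\overline{Y_j}$ and $\mathcal H_h$, except at the one harmonic $\ell=\pm e_j$ that cancels the tangential frequency.

At that exceptional harmonic, momentum would force the high mode to have order zero, so there is no such entry. We are left with the high–high average, and with entries between modes of $\mathcal H_t\oplus\mathcal H_o$ such that
$$(m-m',\mu-\mu')=(\mathbf n\cdot\ell,\ \omega^\circ\cdot\ell),\qquad|\ell|\le L.\tag{5.3}$$

Regard (5.3) as an edge labelled $\ell$, as in the resonance graphs of [PP]. No edge joins $\mathcal H_t$ to $\mathcal H_o$. In a component of the graph in $\mathcal H_o$, fix a base mode and sum the labels along paths starting from it. If more than $d_0$ sums occurred, then $d_0+1$ of them would have length at most $d_0L$, contradicting (N3).

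By (N1), each mode $\alpha$ of the component thus receives one vector $\ell_\alpha$, with $|\ell_\alpha|\le d_0L$, and each label has the form $\ell_\alpha-\ell_\beta$. Assign $e_j$ to $Y_j$, $-e_j$ to $\overline{Y_j}$, and $0$ to the high modes. Conjugation by $\operatorname{diag}(e^{i\ell_\alpha\cdot\varphi})$ makes the remaining terms constant. The high block commutes with $M$, hence with $J$, so it is self-adjoint. This proves items 1, 2, 5 and 6.

For item 3, let $P_h$ be the projection on $\mathcal H_h$. Then
$$K_h=P_hK^\circ+\sum_ja_j^2P_hB_jP_h+O(|a|^3).$$
The compact operators $B_j$ do not depend on $\theta$, because $U_1$ removes exactly the entries with nonzero divisor. Since $P_h\to0$ strongly as $\theta\to0$, we have $\|P_hB_jP_h\|\to0$. Item 3 follows for small $\theta$, which is now fixed.

For item 4, the labels within $\mathcal H_t$ have even length. Hence $K_t=\varepsilon^2K_t'(\xi)+O(\varepsilon^3)$. Write $\partial_{\varphi_j}X_0=\{\eta,X_0\}$, so that $\eta=a_j\Theta_j/\omega_j^\circ+O(\varepsilon^2)$. By (3.1), (5.1) and Lemma 5,
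$$(\partial_t-iA_0)JW_0\eta=O(\varepsilon^{L+1}).$$
Apply $(\Phi^{(1)})^{-1}$, average, and project on $\mathcal H_t$. The leading term gives $K_t'(Y_j-\overline{Y_j})=0$.

The span $E$ of these $\nu$ vectors is its own $J$-orthogonal complement in $\mathcal H_t$. Since $K_t'$ is $J$-self-adjoint and vanishes on $E$, its range lies in $E$. So $(K_t')^2=0$. ∎

Let $d=\dim(\mathcal H_t\oplus\mathcal H_o)$. Unlike $d_0$, this number depends on the degrees. We next remove the resonances that persist identically in $\xi$, by a rotation in the spirit of [E].

**Lemma 8.** After shrinking $Q$, there are finitely many complementary $J$-self-adjoint projections $P_{\ell'}$, indexed by $\ell'\in\mathbb Z^\nu$, with the following properties. They commute with $K^{(1)}$ and preserve its blocks, $P_0$ is the identity on $\mathcal H_h\oplus\mathcal H_t$, and
$$\|\partial_\xi^kP_{\ell'}\|\le C\varepsilon^{-2d_0(|k|+1)}\qquad(|k|\le d).$$
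Put $K_0=K^{(1)}-\sum(\omega\cdot\ell')P_{\ell'}$. The real parts $\mu_1,\dots,\mu_d$ of its eigenvalues on $\mathcal H_t\oplus\mathcal H_o$ are analytic in $(\xi,\varepsilon^{1/p})$ for some integer $p$. The coefficient of $\varepsilon^r$ is homogeneous of degree $r/2$ in $\xi$. Finally,
$$\omega\cdot\ell-\mu_\alpha+\mu_\beta=o(\varepsilon^2)\text{ identically in }\xi\quad\Longrightarrow\quad\ell=0.\tag{5.4}$$

*Proof.* Near a point of $Q\times\{0\}$, take the squarefree part of the characteristic polynomial of the finite part of $K^{(1)}$. Its discriminant is $\varepsilon^kh(\xi,\varepsilon)$ with $h(\cdot,0)\not\equiv0$. Shrink $Q$ around a point where $h(\xi,0)\ne0$. The roots are bounded and form an unramified covering of the product of a polydisc and a punctured disc. Hence they are holomorphic in $(\xi,\varepsilon^{1/p})$. They depend only on $\varepsilon^2\xi$, which gives the homogeneity.

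Let $\tilde\mu_\alpha$ be their real parts. Write $\alpha\sim\beta$ if $\tilde\mu_\alpha-\tilde\mu_\beta=\omega\cdot\ell+o(\varepsilon^2)$ identically for some $\ell$, which is then unique. This is an equivalence relation. So we may choose vectors $\ell'_\alpha$ with $\ell=\ell'_\alpha-\ell'_\beta$ on each class. By Lemma 7 the eigenvalues of $K_t$ form one class, and we take $\ell'_\alpha=0$ there. Then $\mu_\alpha=\tilde\mu_\alpha-\omega\cdot\ell'_\alpha$ satisfies (5.4).

If $\ell'_\alpha\ne\ell'_\beta$, then $\tilde\mu_\alpha-\tilde\mu_\beta$ is not identically $o(\varepsilon^2)$. After shrinking $Q$, it is at least $c\varepsilon^2$ in modulus. On each finite block, let $P_{\ell'}$ be the Riesz projection on the eigenvalues with $\ell'_\alpha=\ell'$. This set of eigenvalues is closed under conjugation, so $P_{\ell'}$ is $J$-self-adjoint. The resolvent is $O(\varepsilon^{-2d_0})$ at distance $c\varepsilon^2$ from the spectrum of a block, and the contour formula gives the bounds. ∎

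Set $\Phi^{(2)}=\sum e^{i\ell'\cdot\varphi}P_{\ell'}$ and $\Phi_0=\Phi^{(1)}\Phi^{(2)}$. Then $\Phi_0$ is $J$-unitary and
$$\Phi_0^{-1}(\partial_t-iA_0)\Phi_0=\partial_t-i(K_0+R_0),\qquad|R_0|_3\le C\varepsilon^{L+1-4d_0}.\tag{5.5}$$
The momentum becomes $M_0+i\mathbf n\cdot\partial_\varphi$. Here $M_0$ preserves the splitting, equals $M$ on $\mathcal H_h$ and vanishes on $\mathcal H_t$. Both $K_0$ and $R_0$ are admissible.

## 6. Non-resonance conditions

For a compact operator $K$ on $\mathcal H$, so that $0\in\operatorname{spec}K$, we use the condition
$$\operatorname{dist}\big(\omega\cdot\ell,\ \operatorname{Re}\operatorname{spec}K-\operatorname{Re}\operatorname{spec}K\big)\ge\gamma_\ell:=\varepsilon^{75}|\ell|^{-\tau}.\tag{6.1}$$
It is a closed condition on $\xi$, and it implies $|\omega\cdot\ell|\ge\gamma_\ell$. Write $\operatorname{ad}_K=[K,\cdot]$, acting on $\mathcal S_4$.

**Lemma 9.** Let $K$ be the orthogonal sum of a compact self-adjoint operator and at most $d$ matrices of size at most $k\le d$. Assume $\|K\|\le b$, with $b\ge1$. If $t\in\mathbb R$ has distance at least $\gamma\in(0,1]$ from $\operatorname{Re}\operatorname{spec}K-\operatorname{Re}\operatorname{spec}K$, then
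$$\|(t-\operatorname{ad}_K)^{-1}\|+\|(t-K)^{-1}\|\le C(b/\gamma)^{2k}.$$
The corresponding statement holds for each block, or pair of blocks, separately.

*Proof.* For the self-adjoint block we use the formula of [BDM]. Choose $h\in L^1(\mathbb R)$ with $\int h(s)e^{isu}ds=1/u$ for $|u|\ge1$. The inverse of $t-\operatorname{ad}_K$ is
$$U\mapsto\gamma^{-1}\int h(s)e^{ist/\gamma}e^{-isK/\gamma}Ue^{isK/\gamma}\,ds.$$
In the other cases, triangularize the matrices unitarily. The operator is then the sum of one whose inverse is bounded by $C/\gamma$ and a strictly triangular one of norm at most $Cb$. The Neumann series has at most $2k$ terms. ∎

**Lemma 10.** Let $E\subset\mathbb R$. Let $K_h(t)$, $t\in E$, be self-adjoint, bounded in $\mathcal S_4$, and Lipschitz with constant $\varepsilon^2/8$ in operator norm. Let $f:E\to\mathbb R$ satisfy $|f(t)-f(t')|\ge\frac12\varepsilon^2|t-t'|$. Then, for $\gamma\le1$,
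$$\big|\{t:\operatorname{dist}(f,\operatorname{spec}K_h-\operatorname{spec}K_h)<\gamma\}\big|\le C\varepsilon^{-2}\gamma^{1/25}.$$

*Proof.* Order the positive and the negative eigenvalues as $\mu_k^\pm$, by decreasing modulus, padding with zeros. By the min–max principle they are Lipschitz with constant $\varepsilon^2/8$. Also $|\mu^\pm_k|\le Ck^{-1/4}$.

Let $\tilde f$ expand distances by at least $\frac38\varepsilon^2$. Treat the indices up to $k$ one by one and the others together. The set where $\tilde f$ is within $\gamma$ of $\pm\operatorname{spec}K_h$ then has measure at most $C\varepsilon^{-2}(k\gamma+k^{-1/4})$. For $k\asymp\gamma^{-4/5}$ this is $C\varepsilon^{-2}\gamma^{1/5}$.

Now consider differences of eigenvalues. If one index is at most $k$, absorb that eigenvalue into $\tilde f$. If both exceed $k$, then $|f|\le\gamma+Ck^{-1/4}$. The total measure is at most $C\varepsilon^{-2}(k\gamma^{1/5}+k^{-1/4})$. Take $k\asymp\gamma^{-4/25}$. ∎

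For $\gamma=\gamma_\ell$ this bound is $C\varepsilon|\ell|^{-\nu-1}$. We apply it on lines parallel to an axis $j$ with $|\ell_j|$ maximal, and then use Fubini's theorem. Since $0\in\operatorname{spec}K_h$, the lemma also bounds the sets where $f$ is close to $0$ or to $\pm\operatorname{spec}K_h$.

**Lemma 11.** After shrinking $Q$, the set $O_0$ where $K_0$ satisfies (6.1) for all $\ell\ne0$ has $|Q\setminus O_0|\le C\varepsilon$.

*Proof.* We bound the excluded measure by $C\varepsilon|\ell|^{-\nu-1}$ for each $\ell$.

For two high eigenvalues, use Lemma 10 with $f=\omega\cdot\ell$. For a high eigenvalue and some $\mu_\alpha$, use $f=\omega\cdot\ell\pm\mu_\alpha$. On $\mathcal H_t$ this is allowed because $\nabla_\xi\mu_\alpha=o(\varepsilon^2)$, by Lemmas 7 and 8. On $\mathcal H_o$, item 2 of Lemma 7 shows that (6.1) can fail only if $|\ell|\ge c\varepsilon^{-2}$. In that case $\varepsilon^2\ell_j$ dominates $\nabla_\xi\mu_\alpha=o(1)$.

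It remains to treat $f=\omega\cdot\ell-\mu_\alpha+\mu_\beta$. Write
$$\mu_\alpha-\mu_\beta=\text{const}+\varepsilon^rh(\xi)+o(\varepsilon^r),$$
where $r$ is the least exponent in $(0,2)$ with nonzero coefficient, or $r=2$ if there is none. The expansion may be differentiated in $\xi$.

If $r<2$, shrink $Q$ so that $h\ne0$ on it. As $h$ is homogeneous of degree $r/2\in(0,1)$, the second radial derivative of $f$ is at least $c\varepsilon^2$ in modulus, for every $\ell$.

If $r=2$, a coordinate derivative of $f$ is at least $\varepsilon^2$ in modulus, except for finitely many $\ell$. For each of these there are two cases.

* If $\xi\cdot\ell-h\not\equiv0$, shrink $Q$ so that this function has no zero. By homogeneity, the radial derivative of $f$ is at least $c\varepsilon^2$ in modulus.
* If $\xi\cdot\ell-h\equiv0$, then (5.4) shows that $f$ tends to a nonzero constant.

The elementary sublevel estimate for first and second derivatives gives $|\{|f|<\gamma_\ell\}|\le C(\gamma_\ell/\varepsilon^2)^{1/2}$, which suffices. ∎

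### Dependence on the parameter

Put
$$\kappa_1=2d_0(75+2d_0)+1,\qquad\kappa_2=\kappa_1+4d_0,\qquad \mathcal N_*=\varepsilon^{-(\kappa_2+2d_0+3)}.$$
Define $B_\ell=\varepsilon^{-\kappa_1}|\ell|^{2d_0\tau}$ for $|\ell|\le\mathcal N_*$, and $B_\ell=|\ell|^{\tau_2}$ for $|\ell|>\mathcal N_*$. The exponent $\tau_2$ is large and depends on $d$. By Lemma 9, condition (6.1) implies
$$\|(\omega\cdot\ell-\operatorname{ad}_K)^{-1}\|,\ \|(\omega\cdot\ell-K)^{-1}\|\le B_\ell\tag{6.2}$$
in two cases:

* for $K=K_0$ and every $\ell\neq0$, since the blocks have size at most $d_0$;
* for $K=K_h\oplus K_t\oplus K_o$, with $K_h$ self-adjoint and $\|K\|\le C\varepsilon^{-2d_0}$, when $|\ell|>\mathcal N_*$, since then $\varepsilon^{-1}\le|\ell|$.

In this way $d$ never enters a power of $\varepsilon$.

For a Banach-valued function $u$ on a closed set $O\subset Q$, define
$$\|u\|^O=\inf_{\tilde u}\sum_{|k|\le d}\frac{\varepsilon^{\kappa_2|k|}}{k!}\sup_Q\|\partial_\xi^k\tilde u\|,$$
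where $\tilde u$ ranges over the $C^d$ extensions of $u$ to $Q$. Estimates for products and for analytic maps carry over to these norms. In them, $K_0$ and $\Phi_0^{\pm1}$ are $O(\varepsilon^{-2d_0})$, and (5.5) still holds.

Suppose that the weighted derivatives of positive order of an operator family $S$ are bounded by $b$ on $Q$, and that $\|S^{-1}\|\le B$ on $O$. Then
$$\|S^{-1}\|^O\le CB(1+bB)^d.\tag{6.3}$$
Indeed, $\|S^{-1}\|\le2B$ within distance $c\varepsilon^{\kappa_2}/(1+bB)$ of $O$, and we multiply $S^{-1}$ by a cutoff at that scale.

Call $K=K_h\oplus K_t\oplus K_o$, defined on $Q$, a *normal form* if $K_h$ is self-adjoint and $\|K-K_0\|^Q\le\varepsilon^{L/4}$. For large $L$, its high block satisfies the hypotheses of Lemma 10. Its weighted derivatives of positive order are $O(\varepsilon^{\kappa_1})$.

We use the following result [PR, Theorem 1].

> Let $Z^d+\sum_jc_j(t)Z^{d-j}$ have coefficients in $C^{d-1,1}([0,1])$. Every continuous root $Z(t)$ is absolutely continuous, and $\|Z'\|_{L^1}\le C(d)\max_j\|c_j\|_{C^{d-1,1}}^{1/j}$.

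**Lemma 12.** Let $K$ be a normal form and let $\mathcal N\ge\mathcal N_*$. The set where (6.1) fails for some $|\ell|>\mathcal N$ has measure at most $C\varepsilon\mathcal N_*/\mathcal N$.

*Proof.* Fix a line parallel to the $j$-th axis, and consider those $\ell$ for which $|\ell_j|$ is maximal. Choose the eigenvalues of $K_t\oplus K_o$ continuously along the line, and let $\mu_\alpha$ be their real parts. Apply the quoted theorem on intervals of length $\asymp\varepsilon^{\kappa_2}$, rescaled to unit length. This gives
$$\int|\mu_\alpha'|\le C\varepsilon^{-2d_0-\kappa_2}.$$

Remove the points where the uncentered maximal function of some $\mu_\alpha'$ exceeds $\varepsilon^2\mathcal N/(4\nu)$. By the weak $(1,1)$ inequality they have measure at most $C\varepsilon\mathcal N_*/\mathcal N$. On the remaining set, each $\mu_\alpha$ is Lipschitz with constant at most $\varepsilon^2|\ell_j|/4$.

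Lemma 10 now applies to $\omega\cdot\ell$, to $\omega\cdot\ell\pm\mu_\alpha$ and to $\omega\cdot\ell-\mu_\alpha+\mu_\beta$. Summing over $|\ell|>\mathcal N$ adds at most $C\varepsilon/\mathcal N$. ∎

## 7. An approximate inverse

Put $\tau_3=\tau+(\tau+1)d$. From now on we use the weights
$$w=\rho\,\max\big(|\ell|,(\varepsilon^{76}n)^{1/\tau_3}\big),\qquad 0\le\rho\le3,$$
and write $\|\cdot\|_{r,\rho}$. Unless called pointwise, all norms include the dependence on $\xi\in O$. We have $X_0-x=O(\varepsilon)$ and $q_0-z=O(\varepsilon)$ in $\|\cdot\|_{r,3}$ for each fixed $r$.

The symbol $\lesssim$ means $\le C\varepsilon^{-\kappa}\sigma^{-C}$, where $\sigma$ is the loss in $\rho$. In particular,
$$\|f\|_{r+1,\rho-\sigma}\lesssim\|f\|_{r,\rho}.$$
When several such estimates are chained, we divide $\sigma$ into equal parts without comment.

A *state* consists of $\rho\in(2,3]$, a closed set $O\subset O_0$, and families $\zeta,\Phi,K,R$ satisfying the following on $O$.

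* **(S1)** $\zeta$ is an odd traveling wave. The family $\Phi$ is $J$-unitary and transforms the momentum as $\Phi_0$ does. The norms $\|\zeta-\zeta_0\|_{k_0+5,\rho}$, $\|q-q_0\|_{3,\rho}$ and $|\Phi^{\pm1}-\Phi_0^{\pm1}|_\rho$ are at most $\varepsilon^{L/4}$.
* **(S2)** $\Phi^{-1}(\partial_t-iA)\Phi=\partial_t-i(K+R)$, where $K$ and $R$ are admissible and $K$ is a normal form.
* **(S3)** For all $\ell\ne0$, (6.2) holds pointwise with $2B_\ell$ in place of $B_\ell$.

In any state, (6.3) gives
$$\|(\omega\cdot\ell-\operatorname{ad}_K)^{-1}\|+\|(\omega\cdot\ell-K)^{-1}\|\le C\varepsilon^{-\kappa_1}|\ell|^C,\qquad\|(\omega\cdot\ell)^{-1}\|\le C\varepsilon^{-75}|\ell|^{\tau_3}.\tag{7.1}$$

Moreover, $K_o$ has an inverse of size $O(\varepsilon^{-\kappa_1})$. So does $\operatorname{ad}_K$ on the entries between $\mathcal H_o$ and $\mathcal H_h\oplus\mathcal H_t$. For $K_0$ this follows from item 2 of Lemma 7 and from Lemma 9. For $K$ it follows by perturbation.

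**Proposition 13.** In any state, let $f=\Pi f$ be an even traveling wave and let $0<\sigma<\rho-2$. There is an even traveling wave $y=\Pi y$ with
$$\|y\|_{3,\rho-\sigma}\lesssim\|f\|_{1,\rho},\qquad\|\mathcal Ty-f\|_{1,\rho-\sigma}\lesssim|R|_\rho\|f\|_{1,\rho}.$$

*Proof.* In Steps 1–3 we use the norms $|\cdot|_\rho$, with values in $H^{-1}$ for data and in $H^1$ for solutions.

**Step 1: solution up to an obstruction.** Let $\mathcal G$ be the Fourier multiplier in $\varphi$ equal to $(i(\omega\cdot\ell-K))^{-1}$ for $\ell\ne0$. For $\ell=0$, let it be $(-iK_o)^{-1}$ on $\mathcal H_o$ and zero on the other two blocks. Put
$$h=-\Phi^{-1}JWGf,\qquad u=\Phi\mathcal Gh,\qquad y_{\rm out}=G(iWu-f).$$

Since $M_0\langle h\rangle=0$, the average of $h$ has no component in $\mathcal H_h$. Let $v$ be its component in $\mathcal H_t$. Then $(\partial_t-iK)\mathcal Gh=h-v$, and (S2) gives
$$JWy_{\rm out}=iAu-JWGf=\partial_tu+\Phi(v+iR\mathcal Gh).$$
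These terms, and $u$ itself, are $\mathcal H$-valued traveling waves, so they have zero average. Since $\Delta_Xy_{\rm out}=f-iWu$, we obtain
$$\mathcal T\Pi y_{\rm out}=f+E_1f+E_2f,$$
where
$$E_1f=-\Pi\Delta_X\langle y_{\rm out}\rangle+iW\partial_t^{-1}\Phi v,\qquad E_2f=-W\partial_t^{-1}\Phi R\mathcal Gh.$$
By (7.1), $|y_{\rm out}|_{\rho-\sigma}\lesssim|f|_\rho$ and $|E_2f|_{\rho-\sigma}\lesssim|R|_\rho|f|_\rho$.

**Step 2: the obstruction is small if $Pf=0$.** We claim that in this case
$$\|v\|+\|\langle y_{\rm out}\rangle\|_{H^1}\le C\varepsilon^{L/4-\kappa}|f|_1.\tag{7.2}$$

In the formulas for these two quantities, delete the harmonics $|\ell|>\mathcal N_*$ from $\mathcal G$. Then replace $G,W,\Phi,K$ by $G_0,W_0,\Phi_0,K_0$. By (S1), (7.1) and the resolvent identity, the errors satisfy (7.2). Here the weight $e^{|\ell|}$ absorbs all powers of $|\ell|$.

The projections $P_{\ell'}$ commute with $K_0$. So $\Phi^{(2)}\mathcal G(\Phi^{(2)})^{-1}$ is now again a Fourier multiplier. Also, $\Phi^{(2)}$ does not affect components in $\mathcal H_t$.

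Finally, replace $G_0$ and $(\Phi^{(1)})^{\pm1}$ by trigonometric polynomials of degrees $L$ and $(d_0+1)L$. By (4.1) and Lemma 7 this costs $C\varepsilon^{L-\kappa}|f|_1$. The resulting formulas shift harmonics by at most $2L+2(d_0+1)L=L_1$. As $f$ has only harmonics $|\ell|>L_1$, both averages now vanish. This proves (7.2).

Since $\rho>2$, it follows that
$$|E_1f|_1\le C\varepsilon^{L/4-\kappa}|f|_1,\qquad|E_1f|_{\rho-\sigma}\lesssim|f|_1.\tag{7.3}$$

**Step 3: removing the obstruction.** Lemma 6 remains true for $\mathcal T$, by (S1). For general even $f$, put
$$y_{\rm in}=(P\mathcal TP)^{-1}Pf,\qquad f'=f-\mathcal Ty_{\rm in}.$$
Then $Pf'=0$, and $|f'|_{\rho'}\le C\varepsilon^{-2}|f|_{\rho'}$ for $0\le\rho'\le\rho$.

Let $\Sigma$ be the projection on real even functions; it commutes with $\mathcal T$. Define $\mathcal Pf=y_{\rm in}+\Sigma\Pi y_{\rm out}[f']$ and $\tilde E_jf=\Sigma E_jf'$. Then
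$$\mathcal T\mathcal P=1+\tilde E_1+\tilde E_2.$$
By (7.3), $\tilde E_1$ has norm at most $\frac12$ for $|\cdot|_1$. Let $\tilde f=(1+\tilde E_1)^{-1}f$. Since $\tilde f=f-\tilde E_1\tilde f$, (7.3) also gives $|\tilde f|_{\rho-\sigma}\lesssim|f|_\rho$.

Thus $y'=\mathcal P\tilde f$ satisfies $\mathcal Ty'=f+e$, with
$$|y'|_{\rho-\sigma}\lesssim|f|_\rho,\qquad|e|_{\rho-\sigma}\lesssim|R|_\rho|f|_\rho.$$

**Step 4: regularity in $x$.** Let $P_e$ project on the components with $\ell\ne0$ and $n>\varepsilon^{-76}|\ell|^{\tau_3}$, and let $P_b=\Pi-P_e$. On the range of $P_b$ the weight is $\rho|\ell|$. So, for fixed $r$,
$$\|P_bf\|_{r,\rho-\sigma}\lesssim|f|_\rho.\tag{7.4}$$

On the range of $P_e$, the multiplier $\partial_t^{-1}$ is $O(\varepsilon n)$ by (7.1). Hence $\mathcal TP_e=\Delta P_e+O(\varepsilon)$, with no loss in $\rho$. This holds from $H^1$-valued to $H^{-1}$-valued functions, and also from $\|\cdot\|_3$ to $\|\cdot\|_1$. So $P_e\mathcal TP_e$ has a bounded inverse in both scales. Set
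$$y=P_by'+(P_e\mathcal TP_e)^{-1}P_e(f-\mathcal TP_by').$$
By (7.4), $y$ satisfies the required bound. Moreover,
$$y'-y=(P_e\mathcal TP_e)^{-1}P_ee,\qquad\mathcal Ty-f=P_b\big(e-\mathcal T(y'-y)\big).$$
A second use of (7.4) bounds the error. ∎

## 8. Proof of Theorem 1

We combine a Newton scheme using approximate inverses, as in [Z], with one reducibility step at each stage. Put
$$\rho_s=2+2^{-s},\qquad\delta_s=\varepsilon^{(L/2)(4/3)^s},\qquad\mathcal N_s=\max\big(\mathcal N_*,\delta_s^{-1/(2\tau_2)}\big).$$
We construct states $(\rho_s,O_s,\zeta_s,\Phi_s,K_s,R_s)$ such that, with $F_s=F(\zeta_s,\omega)$,
$$|R_s|_{\rho_s}\le\delta_s,\qquad\|F_s\|_{1,\rho_s}\le\delta_s^{3/2}.\tag{8.1}$$

Lemmas 5 and 11, together with (5.5) and (6.2), give the state $s=0$. At step $s$ the loss of radius is $2^{-s-1}$. For large $L$ and small $\varepsilon$, the factor implicit in $\lesssim$ therefore satisfies
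$$C\varepsilon^{-\kappa}2^{Cs}\le\tfrac12\delta_s^{-1/6}\qquad\text{for all }s.\tag{8.2}$$

**Newton step.** Apply Proposition 13 to $f=F_s$. Put $\eta=-\partial_t^{-1}y$ and $\zeta_{s+1}=\zeta_s+\Lambda_{\zeta_s}\eta$. This is an odd traveling wave. The increments of $\zeta$ and $q$ in the norms of (S1), and the increment of $A$, are $\lesssim\delta_s^{3/2}$.

By (3.2), $F_{s+1}$ is the sum of $F_s-\mathcal Ty$, of $\Pi\{\eta,F_s\}$ and of a quadratic Taylor remainder. Hence
$$\|F_{s+1}\|_{1,\rho_{s+1}}\lesssim\delta_s^{5/2}.$$
By (8.2) this is at most $\delta_s^2=\delta_{s+1}^{3/2}$.

**Reducibility step.** Let $[R_s]$ be the block-diagonal part of $\langle R_s\rangle$ for the splitting $\mathcal H_h\oplus\mathcal H_t\oplus\mathcal H_o$. Solve
$$\partial_tU-i[K_s,U]=R_s-[R_s].$$
For $\ell\ne0$ we use (7.1). For $\ell=0$, the entries between $\mathcal H_h$ and $\mathcal H_t$ vanish by conservation of momentum. The other off-diagonal entries are covered by the statement following (7.1). By uniqueness, $U$ is admissible, and $|U|_{\rho_{s+1}}\lesssim\delta_s$.

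Put $\Phi_{s+1}=\Phi_se^{iU}$ and $K_{s+1}=K_s+[R_s]$. Then the identity in (S2) holds with
$$R_{s+1}=e^{-iU}R_se^{iU}-[R_s]-\int_0^1e^{-itU}(R_s-[R_s])e^{itU}dt+\Phi_{s+1}^{-1}(A_{s+1}-A_s)\Phi_{s+1}.$$
Thus $|R_{s+1}|_{\rho_{s+1}}\lesssim\delta_s^2+\delta_s^{3/2}$. By (8.2) this is at most $\delta_{s+1}$.

The high block of $[R_s]$ commutes with $M$, hence with $J$, so it is self-adjoint. Extend $[R_s]$ to $Q$ with norm at most $C\delta_s$, keeping it block diagonal and its high block self-adjoint. All increments occurring in (S1) and (S2) are at most $\delta_s^{5/6}$, and $\sum_s\delta_s^{5/6}\le\varepsilon^{L/4}$. So (S1) and (S2) persist.

**Exclusion of parameters.** Let $O_{s+1}$ be the subset of $O_s$ where $K_{s+1}$ satisfies (6.1) for all $|\ell|>\mathcal N_s$.

To check (S3), fix $\ell$. Let $s'\le s+1$ be the last index at which (6.1) was imposed on $K_{s'}$ for this $\ell$. Then (6.2) holds for $K_{s'}$. For $s'\le k\le s$ we have $|\ell|\le\mathcal N_k$, and hence $B_\ell\le\delta_k^{-1/2}$. When $|\ell|\le\mathcal N_*$, this uses $B_\ell\le\varepsilon^{-\kappa}$ and the choice of $L$. Therefore, pointwise,
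$$B_\ell\|K_{s+1}-K_{s'}\|\le C\sum_k\delta_k^{1/2}\le\tfrac14.$$
A Neumann series gives (S3), and the induction is complete.

Let $O_\varepsilon=\bigcap_sO_s$. The numbers $\delta_s^{-1/(2\tau_2)}$ exceed $\mathcal N_*$ after a number of steps independent of $\varepsilon$, and then grow faster than geometrically. Lemmas 11 and 12 give
$$|Q\setminus O_\varepsilon|\le C\varepsilon+C\varepsilon\sum_s\mathcal N_*/\mathcal N_s\le C\varepsilon.$$

**The limit.** For $\xi\in O_\varepsilon$, the vector $\omega$ is Diophantine by (6.1). The sequence $\zeta_s$ converges in $\|\cdot\|_{k_0+5,2}$ to an odd traveling wave $\zeta$ with $F(\zeta,\omega)=0$. The factor $e^w$ grows faster than every power of $|\ell|+n$, so $X=X(\zeta)$ is smooth on $\mathbb T^\nu\times S^2$. Each $X(\varphi,\cdot)$ preserves area and is $C^1$-close to the identity, so it is a diffeomorphism.

Define $\psi$ by $\partial_tX=u_\psi\circ X$. By §3, items 1 and 3 of Theorem 1 hold. By (S1) and Lemma 5,
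$$X=x+\{\zeta^{(1)},x\}+O(\varepsilon^2)\quad\text{in }C^{k_0+2}.$$
Hence $\psi=\sum_ja_j\Theta_j+O(\varepsilon^2)$ in $C^{k_0}$, which is item 2. ∎
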